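\documentclass[letterpaper,11pt]{article}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newcommand{\head}[1]{\par\vspace{3ex}\noindent{\bf #1}\par\nopagebreak\vspace{2ex}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof.}\hspace{0.5em}}{\qed\par\vspace{2ex}}
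\newtheorem{thm}{Theorem}[subsection]
\newtheorem{theorem}[thm]{Theorem.}
\newtheorem{lemma}[thm]{Lemma.}
\newtheorem{proposition}[thm]{Proposition.}
\renewcommand{\labelenumi}{\roman{enumi})}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large Potential transfer of Siegel cusp forms of degree $4$}

\vspace{3ex}
\begin{minipage}{75ex}
\small
{\sc Abstract.} Let $F$ be a cuspidal Siegel eigenform of degree $4$, full level and arbitrary scalar weight, whose standard transfer to $\GL_9$ is cuspidal. We prove that over a suitable totally real field $F$ has a spin lifting to a cuspidal representation of $\GL_{16}$, functorial at every place. The spin Galois representation of $F$ is never regular. We get around this by working on a definite form of $\SO_{16}$, where we continue the lifting along a $p$-adic family and then show that the limit is classical. As an application we obtain analytic properties, over $\Q$, of the $L$-functions of $F$ of degrees $16$, $84$ and $126$.
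\end{minipage}
\end{center}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

We first recall what is known about the transfer of Siegel modular forms to general linear groups. We then state our results and outline the proof.

\head{Siegel modular forms}

Let $F$ be a cuspidal Hecke eigenform for $\Sp_{2n}(\Z)$ of weight $k_1\geq\ldots\geq k_n>n$. The classical forms of \emph{scalar weight} $k$ are those with $k_1=\ldots=k_n=k$. Let $\pi_F$ be the associated representation of $\mathrm{PGSp}_{2n}(\A)$. Its Satake parameters $c_\ell(F)$ are conjugacy classes in $\Spin_{2n+1}(\C)$. This group has a standard representation of dimension $2n+1$ and a spin representation of dimension $2^n$. Only the latter is faithful, and its trace at $c_\ell(F)$ is the normalized eigenvalue of the Hecke operator $T(\ell)$.

\head{Functoriality}

Let $K$ be a number field. We call an automorphic representation $\Pi$ of $\GL_{2^n}(\A_K)$ a \emph{strong lifting of $F$ over $K$} if, for every place $v$ of $K$ above a place $u$ of $\Q$, the $L$-parameter of $\Pi_v$ is obtained from that of $\pi_{F,u}$ by composing with the spin representation and restricting to $K_v$. Langlands' conjectures predict such a lifting over every $K$.

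For $n=2$ and scalar weight, Pitale, Saha and Schmidt \cite{PSS} constructed a strong cuspidal lifting over $\Q$ of every $F$ outside the Saito-Kurokawa space. They also constructed the transfer to $\GL_5$. Their theorem has since been extended to all cuspidal representations of $\GSp_4$ \cite{Ar,GT}, and the standard transfer to $\GL_{2n+1}$ is known in every degree \cite{Ar,CFK}. The results on which Arthur's work was conditional are supplied in \cite{AGI,HD}. We say that $F$ is of \emph{general type} if its standard transfer is cuspidal. For $n=2$ this excludes exactly the Saito-Kurokawa lifts.

Much less is known about the spin lifting. Chenevier and Gan \cite{CG} obtained it for $n=3$ by means of triality. In higher degree, Kret and Shin \cite{KS} proved that it exists over some totally real field, provided that the representation has a Steinberg component and that the $2^n$ numbers
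\begin{equation}\label{weightseq}
 \tfrac12(\pm w_1\pm\ldots\pm w_n),\qquad w_i=k_i-i,
\end{equation}
are distinct. Such weights are called \emph{spin-regular}. At full level the Steinberg condition can be dropped, thanks to the Galois representations of Ta\"ibi \cite{Ta25}. But no scalar weight is spin-regular once $n\geq4$, because $w_1+w_4=w_2+w_3$. These results therefore apply to no classical Siegel modular form beyond degree $3$.

\head{The transfer to $\GL_{16}$}

Our main result treats all scalar weights in degree $4$. It has no hypothesis of ordinarity and none on residual representations.

\vspace{2ex}\noindent
{\bf Theorem A:} \emph{Let $F$ be a cuspidal eigenform for $\Sp_8(\Z)$ of any scalar weight and of general type. Let $S$ be a finite set of primes. Then there is a totally real Galois extension $K/\Q$, in which all primes of $S$ split completely, such that $F$ has a strong lifting to a cuspidal representation of $\GL_{16}(\A_K)$. The same holds over every subfield $K'$ for which $K/K'$ is solvable. These liftings are orthogonal.}

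\head{The repeated weight}

For $n=4$ and scalar weight $k$, the numbers (\ref{weightseq}) are
\begin{equation}\label{scalareq}
 \pm(2k-5),\ \pm(k-1),\ \pm(k-2),\ \pm(k-3),\ \pm(k-4),\ \pm2,\ \pm1,\ 0,\ 0.
\end{equation}
There are no cusp forms with $k<8$ (see \cite{CT}), so zero is the only repetition. The expected lifting is not cohomological, and the potential automorphy theorems of \cite{BLGGT,PT} do not apply to it. However, (\ref{scalareq}) \emph{is} a regular infinitesimal character for $\SO_{16}$, since the roots of that group are the $\pm e_i\pm e_j$ with $i\neq j$. We shall look for the lifting on a form of $\SO_{16}$ that is compact at infinity.

In any degree, let us call a weight \emph{nearly regular} if the non-zero numbers in (\ref{weightseq}) are distinct and zero occurs at most twice. For reasons of parity, zero can occur only if $n\equiv0,3\pmod4$.

\head{$p$-adic families}

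Theorem A follows from a result that moves the lifting from spin-regular to nearly regular weight without enlarging the base field.

\vspace{2ex}\noindent
{\bf Theorem B:} \emph{Let $n\geq4$ with $n\equiv0,3\pmod4$. Let $F$ be a cuspidal eigenform for $\Sp_{2n}(\Z)$ of general type and nearly regular weight. Then there are a prime $p$ and a cuspidal eigenform $F'$ for $\Sp_{2n}(\Z)$, of general type and spin-regular weight, with the following property. If $p$ splits completely in a totally real field $K$, and $F'$ has a strong cuspidal lifting over $K$, then so does $F$.}

\vspace{2ex}
The proof has three steps. We first choose $p$, and a refinement of $F$ at $p$ in general position with respect to the Hodge filtration. The form $F'$ is a member of the resulting $p$-adic family. Next we show that if $F'$ gives a point of the eigenvariety of $\SO_{2^n}$ over $K$, then so does every member of the family. Finally we prove that the point given by $F$ is classical. If it were not, it would have a companion point, and the crystalline periods at the companion would contradict the choice of refinement.

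\head{Applications}

Let $\rho_{16}$ be the spin representation of $\Spin_9(\C)$. Let $\rho_9,\rho_{36},\rho_{84},\rho_{126}$ be the first four exterior powers of the standard representation.

\vspace{2ex}\noindent
{\bf Theorem C:} \emph{Let $F$ be as in Theorem A. For $\rho=\rho_{16},\rho_{84},\rho_{126}$, the completed $L$-function $L(s,\pi_F,\rho)$ is meromorphic, satisfies the expected functional equation, and has neither zeros nor poles in ${\rm Re}(s)\geq1$. The spin $L$-function $L(s,\pi_F,\rho_{16})$ is entire. If $\ell^{2k-5}a(\ell)$ is the eigenvalue of $T(\ell)$, then, summing over primes,}
$$
 \sum_{\ell\leq x}a(\ell)=o\Big(\frac x{\log x}\Big),\qquad\sum_{\ell\leq x}a(\ell)^2\sim\frac x{\log x}.
$$

\head{Further remarks}

The second step of the proof adapts the analytic continuation of functoriality of Newton and Thorne \cite{NT21}. It rests on their vanishing theorem for adjoint Selmer groups and on the work of Kisin and of Bella\"iche and Chenevier. The use of companion points in the third step follows Chenevier \cite{Ch11}. What we add is the passage through the even orthogonal group, which lets these arguments reach an irregular weight.

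Our results fall short of the full conjecture in two ways. We do not prove that one can take $K=\Q$ in Theorem A, although Theorem B reduces this to the spin-regular case. Nor do we treat scalar weights in degree $n\geq5$, where non-zero numbers are repeated in (\ref{weightseq}).

\section*{Notation}
\addcontentsline{toc}{section}{Notation}

\subsubsection*{Groups and weights}
\begin{enumerate}
\item Throughout, $n\geq4$, $n\equiv0,3\pmod4$ and $N=2^n=2m$. We put $\hat G=\Spin_{2n+1}$ and fix a Borel subgroup $B=TU$. For these $n$ the spin representation is orthogonal.
\item $\Xi$ is the set of the $N$ weights of the spin representation. It generates $X^*(T)$, the Weyl group acts transitively on it, and every root is a difference of two of its elements.
\item \emph{Eigenform} means cuspidal Hecke eigenform for $\Sp_{2n}(\Z)$ with $k_n>n$. The sum of the $k_i$ is even, so $w=(w_1,\ldots,w_n)$ is a strictly dominant cocharacter of $T$. The numbers (\ref{weightseq}) are the integers $\langle\xi,w\rangle$, $\xi\in\Xi$.
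\item For $h\in\Z$, let $I(h)$ be the representation of the real Weil group induced from $z\mapsto(z/\bar z)^h$. The parameter of $\pi_{F,\infty}$, composed with $\spin$, is the sum of the $I(\langle\xi,w\rangle)$ over $\xi\in\Xi/\pm1$.
\end{enumerate}

\subsubsection*{$p$-adic objects}
\begin{enumerate}
\item When working at a prime $p$ we identify $\C$ with $\bar\Q_p$, and normalize $\val(p)=1$. Frobenius elements are geometric, and the cyclotomic character has Hodge-Tate weight $-1$.
\item Rigid spaces are taken over a sufficiently large finite extension of $\Q_p$. A set \emph{accumulates} at a point if it is Zariski dense in each member of a basis of affinoid neighborhoods of that point.
\item For a split torus $T_0$, let $\cW(T_0)$ be the rigid space of continuous homomorphisms $\Z_p^\times\to T_0$. Its \emph{integral} points are the cocharacters.
\end{enumerate}

\section{Galois representations and distinguished refinements}

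In this section we determine the image of the spin Galois representation, dispose of spin-regular weights, and make the local choice on which the rest of the proof depends.

\subsection{The spin Galois representation}

\begin{theorem}\label{galoistheorem}
 For every eigenform $F$ and prime $p$ there is a continuous semisimple homomorphism $\rho_F:G_\Q\to\hat G(\bar\Q_p)$ with the following properties.
 \begin{enumerate}
 \item It is unramified at each $\ell\neq p$, and the semisimple part of $\rho_F({\rm Frob}_\ell)$ lies in $c_\ell(F)$.
 \item It is crystalline at $p$, and $\std\circ\rho_F$ has Hodge-Tate weights $0,\pm w_1,\ldots,\pm w_n$.
 \item If $\std\circ\rho_F$ is irreducible, then $F$ is of general type.
 \item If $F$ is of general type, then every $c_\ell(F)$ is unitary, and the crystalline Frobenius of $\std\circ\rho_F$ has the eigenvalues of $\std(c_p(F))$. Moreover, for $p$ in a set of positive density, $\std\circ\rho_F$ is irreducible for every identification of $\C$ with $\bar\Q_p$.
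 \end{enumerate}
\end{theorem}
Part i) and the crystallinity are \cite[Thm.\ 2]{Ta25}, after a Tate twist. The representation $\std\circ\rho_F$ is the sum of those attached to the constituents of the standard transfer. The remaining assertions thus follow from \cite[Thm.\ 2.1.1]{BLGGT} and \cite[Thm.\ 1.7]{PT}. We put $r_F=\spin\circ\rho_F$.

\begin{lemma}\label{imagelemma}
 If $F$ has nearly regular weight and $\std\circ\rho_F$ is irreducible, then every open subgroup of $G_\Q$ has Zariski dense image in $\hat G$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the Zariski closure of the image of $\std\circ\rho_F$. It suffices to prove $\Gamma=\SO_{2n+1}$. A representation of $\Gamma/\Gamma^0$ gives an Artin representation that is unramified outside $p$ and crystalline at $p$. This is unramified everywhere, hence trivial. So $\Gamma$ is connected. Since it acts irreducibly and orthogonally, it is semisimple.

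The Hodge-Tate cocharacter factors through $\Gamma$ and maps the weights of $\Gamma$ bijectively to $0,\pm w_1,\ldots,\pm w_n$. There is no relation $\pm w_a\pm w_b\pm w_c=0$ with distinct $a,b,c$. Indeed, since $n\geq4$, taking all other signs positive would produce a repeated positive number in (\ref{weightseq}). Hence there are no three non-zero weights $\alpha,\beta,\alpha+\beta$ that are distinct up to sign.

Zero is a weight, since the representation is self-dual of odd dimension. So the short roots of every simple factor are weights. Two simple factors would give a forbidden triple, and so would a subsystem $A_2$ of short roots. Thus $\Gamma$ has type $B_r$ with $r\geq1$, and its weights lie in the root lattice $\Z^r$. If $r=1$, the weights $1,2,3$ form a forbidden triple. If $r\geq2$ and the highest weight is not $e_1$, then $e_1,e_2,e_1+e_2$ are weights, which is again forbidden. So the representation is the standard one, and $r=n$.
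\end{proof}

\subsection{Spin-regular weights}

The following is the full level analogue of the result of Kret and Shin mentioned in the introduction.

\begin{proposition}\label{regularprop}
 Let $F$ be of general type and spin-regular weight.
 \begin{enumerate}
 \item For every finite set $S$ of primes there is a totally real Galois field $K$, in which $S$ splits completely, such that $F$ has a strong cuspidal lifting over every $K'\subset K$ with $K/K'$ solvable.
 \item For every $p$, the Frobenius on $\Dc(r_F)$ has the eigenvalues of $\spin(c_p(F))$.
 \end{enumerate}
\end{proposition}
\begin{proof}
The $r_F$ form a pure, regular, weakly compatible system. It is orthogonal with trivial multiplier, hence odd and polarized. By Theorem \ref{galoistheorem} and Lemma \ref{imagelemma}, its members above a set of primes of positive density are irreducible on every open subgroup.

Restrict the system to an imaginary quadratic field. By \cite[Thm.\ 2.1.16]{CEG}, a system with these properties becomes automorphic over a Galois CM extension $L$, which can be chosen so that $S$ splits completely in the maximal totally real subfield $K$. Solvable descent \cite[Lemma 2.2.2]{BLGGT} gives a cuspidal representation over each $K'$. We twist it to be unitary.

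Local-global compatibility \cite[Thm.\ 2.1.1]{BLGGT}, applied in two different residue characteristics, identifies all its finite components. The archimedean components are determined by the Hodge-Tate weights and purity, since no weight is zero. This proves i). For ii), take $S=\{p\}$ and use local-global compatibility at $p$ for the $p$-adic representation.
\end{proof}

\subsection{A distinguished refinement}\label{refinementsec}

From now on $F$ is a fixed eigenform of general type and nearly regular weight $w$.

Perturb $w$ slightly, as a real cocharacter, so that its values on $\Xi$ become distinct. Number the elements $\xi_1,\ldots,\xi_N$ of $\Xi$ in decreasing order of these values. Then $\xi_{N+1-i}=-\xi_i$ and
\begin{equation}\label{ordereq}
 \langle\xi_1,w\rangle>\ldots>\langle\xi_m,w\rangle\geq0.
\end{equation}
Let $\mathfrak c$ be the non-empty open cone of all $w'$ with $\langle\xi_1,w'\rangle>\ldots>\langle\xi_N,w'\rangle$. Its elements are strictly dominant. Put $\lambda_i=\xi_1+\ldots+\xi_i$. This weight of $\Lambda^i\spin$ is the unique maximum for any element of $\mathfrak c$, so its weight space is a $B$-stable line.

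Call $t\in T$ \emph{generic} if $\chi(t)\neq\pm1$ for every non-zero character $\chi=\sum a_i\xi_i$ with $a_i\in\{0,\pm1\}$. The elements of $\hat G$ with non-generic semisimple part form a proper closed subset, stable under conjugation. By Lemma \ref{imagelemma} and the Chebotarev density theorem for $\ell$-adic Lie groups \cite{Se}, the class $c_p(F)$ is generic for a set of primes of density one. \emph{We fix an odd prime $p$ such that $c_p(F)$ is generic and the $p$-adic representation $\std\circ\rho_F$ is irreducible.}

\begin{lemma}\label{refinementlemma}
 There is a $t\in T$ in the class $c_p(F)$ such that, for $1\leq i<N$, the space
 $$
  \Fil^{1-\langle\lambda_i,w\rangle}\Dc(\Lambda^ir_F)
 $$
 contains no Frobenius eigenvector with eigenvalue $\lambda_i(t)$.
\end{lemma}
\begin{proof}
The functor $V\mapsto\Dc(V\circ\rho_F)$ is a fiber functor on representations of $\hat G$. After trivializing it, Frobenius becomes an element $\varphi$ of $\hat G(\bar\Q_p)$. By Theorem \ref{galoistheorem} iv), $\varphi$ is regular semisimple and lies in $\pm c_p(F)$. The stabilizer of the Hodge filtration is a Borel subgroup.

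The Weyl translates of the big cell cover the flag variety. Hence some Borel subgroup containing $\varphi$ is opposite to this stabilizer. After a conjugation we may assume that the two are $B$ and its opposite with respect to $T$. Then $\varphi\in\pm tU$ with $t\in T\cap c_p(F)$, and the filtration is split by placing each weight $\chi$ in degree $-\langle\chi,w\rangle$.

Up to sign, the eigenvalues of $\varphi$ on $\Lambda^i\spin$ are the values of the weights at $t$. Since $t$ is generic, only the weight $\lambda_i$ can give $\pm\lambda_i(t)$. An eigenvector as in the statement must therefore span the $B$-stable line of weight $\lambda_i$. That line has degree exactly $-\langle\lambda_i,w\rangle$.
\end{proof}

We fix such a $t$.

\section{$p$-adic families}

\subsection{Crystalline periods}\label{periodsec}

Let $X$ be a reduced affinoid and $R:G_{\Q_p}\to\GL_N(\cO(X))$ a continuous representation. Suppose given continuous characters $h_i:\Z_p^\times\to\cO(X)^\times$ and units $\theta_i\in\cO(X)^\times$ for $1\leq i\leq m$. We extend these by $h_{N+1-i}=h_i^{-1}$ and $\theta_{N+1-i}=\theta_i^{-1}$. At a point where $h_i$ is an integral power, we denote the exponent by $h_i$ as well.

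Call $x\in X$ a \emph{$C$-large point} if the $h_i$ are integers at $x$ with $h_i-h_{i+1}>C$ for $1\leq i<N$, and $R_x$ is crystalline with Hodge-Tate weights $-h_i$ and Frobenius eigenvalues $\theta_i(x)p^{-h_i}$.

\begin{proposition}\label{periodprop}
 Assume that $X$ has a Zariski dense set $\Sigma$ of $0$-large points, and that for every $C$ the $C$-large points of $\Sigma$ accumulate at each point of $\Sigma$.
 \begin{enumerate}
 \item Let $x$ be a point at which the $h_i$ are integers, in any order, and $R_x$ is crystalline. Then $\Fil^{-(h_1+\ldots+h_i)}\Dc(\Lambda^iR_x)$ contains a Frobenius eigenvector with eigenvalue $\prod_{a\leq i}\theta_a(x)p^{-h_a}$.
 \item Let $x\in\Sigma$ be $C$-large with $C>2N\max_i|\val\,\theta_i(x)|$, and assume that no two Frobenius eigenvalues have ratio $p$. Consider a tangent vector at $x$ along which all $h_i$ are constant. Then the corresponding deformation of $R_x$ is crystalline. If this deformation is trivial, then all $\theta_i$ are constant along the vector.
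 \end{enumerate}
\end{proposition}
\begin{proof}
We follow the proof of \cite[Thm.\ 4.4.1]{BC}. It has to be recalled because our weights will satisfy linear relations.

Regard the $h_i$ as Galois characters through the cyclotomic character, and put $M_i=\Lambda^iR\otimes(h_1\cdots h_i)^{-1}$. At a $C$-large point, $M_i$ has lowest weight $0$, all its other weights exceed $C$, and $\theta_1\cdots\theta_i$ is a Frobenius eigenvalue. These are the hypotheses of Kisin's theorem \cite{Ki}, in the form \cite[Thm.\ 3.3.3]{BC}. The theorem says that $\Dc^+(M_{i,x})^{\varphi=\theta_1\cdots\theta_i}\neq0$ for every $x$, which gives i). It also says that, where this eigenvalue is simple, the corresponding module over any Artinian quotient of the local ring is free of rank one.

In the situation of ii), the bound on $C$ shows that the product of the first $i$ Frobenius eigenvalues has smaller valuation than any other product of $i$ of them. This valuation is also less than the second smallest Hodge-Tate weight of $\Lambda^iR_x$. So the refinement is regular and, by weak admissibility, non-critical.

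By \cite[Thm.\ 2.5.6]{BC}, the freeness just obtained implies that the deformation is trianguline for this refinement. Its Sen polynomial is constant with distinct integer roots, so it is Hodge-Tate. We have ${\rm Hom}(R_x,R_x(-1))=0$, and under this condition a Hodge-Tate trianguline deformation of a non-critical refinement is crystalline \cite[Thm.\ 2.5.1]{BC}. If the deformation is trivial, then the eigenvalue $\theta_1\cdots\theta_i$ on a free submodule of rank one must be constant, for each $i$.
\end{proof}

Our representations $R$ will come from global pseudocharacters. Recall that a pseudocharacter which is irreducible at a point is the trace of a representation on an affinoid neighborhood of that point \cite[Sect.\ 4.3]{BC}.

\subsection{Families of Siegel modular forms}\label{siegelsec}

Since $t$ is unitary and generic, $\pi_{F,p}$ is a full unramified principal series. So it has an Iwahori-fixed eigenvector with parameter $t$. The eigenvalues of the normalized $U_p$-operators on it are encoded by the element $t\,w(p)$ of $T$.

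The theorem of Andreatta, Iovita and Pilloni \cite[Thm.\ 1.1]{AIP} places this eigenvector in a family. (Tame level one is obtained from an auxiliary principal level by taking invariants.) Choosing an irreducible component, we obtain the following data:
\begin{itemize}
\item a reduced, irreducible affinoid $\cC$, finite and surjective over a polydisc around $w$ in $\cW(T)$;
\item Satake parameters $c_\ell$ for $\ell\neq p$, and an element $\theta$ of $T$, all varying analytically on $\cC$;
\item a point $x_F$ of weight $w$ at which $c_\ell=c_\ell(F)$ and $\theta=t\,w(p)$.
\end{itemize}
Moreover, a point $x$ whose weight $w'$ is integral, dominant and far enough from the walls comes from a classical cusp form of Iwahori level, with parameter $t'=\theta(x)w'(p)^{-1}$ at $p$.

The valuations of the $\xi_i(\theta)$ are bounded on $\cC$. So for $w'$ far from the walls we have $|\val\,\alpha(t')|>1$ for all roots $\alpha$. The principal series is then irreducible, and $x$ comes from an eigenform of full level.

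By \cite[Prop.\ 7.1.1]{Ch04}, the standard and spin Galois representations of these eigenforms interpolate to pseudocharacters on $\cC$. Both are irreducible at $x_F$, hence on a dense Zariski open subset $\cC^0$. The eigenforms in $\cC^0$ are of general type.

Let $h_i$ be the composition of the weight with $\xi_i$, and let $\theta_i=\xi_i(\theta)$. By Proposition \ref{regularprop} ii), points of $\cC^0$ with integral weight deep enough in $\mathfrak c$ are $C$-large for the spin representation. Since $\mathfrak c$ is an open cone, such points accumulate at every point of $\cC$ of integral weight.

\subsection{The definite orthogonal group}\label{orthogonalsec}

Let $K$ be a totally real field of degree $d$ in which $p$ splits completely. Our identification of $\C$ with $\bar\Q_p$ matches its real places with its places above $p$.

Let $G$ be the special orthogonal group over $K$ of the even unimodular lattice $E_8^{N/8}$. It is compact at the real places. At every finite place it is split, and the lattice defines a hyperspecial subgroup. The dual torus is $T'=\mathbb G_m^m$. The infinitesimal characters of the finite-dimensional representations are the integral vectors with
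\begin{equation}\label{dominanteq}
 h_1>\ldots>h_{m-1}>|h_m|.
\end{equation}
The outer automorphism, denoted by $*$, inverts the last coordinate of $T'$. We shall use the closed immersion
$$
 j=(\xi_1,\ldots,\xi_m):\:T\longrightarrow T'.
$$

The next theorem is contained in the classification of Arthur \cite{Ar} and Ta\"ibi \cite{Ta19}. For the assertion about cuspidal supports see \cite{Mo}.

\begin{theorem}\label{arthurtheorem}
 \begin{enumerate}
 \item Every automorphic representation $\sigma$ of $G(\A_K)$ has a transfer $\Pi=\Pi_1[d_1]\boxplus\ldots\boxplus\Pi_s[d_s]$ to $\GL_N(\A_K)$, with self-dual unitary cuspidal $\Pi_i$. The transfer is compatible with Satake parameters, cuspidal supports and infinitesimal characters. If all $d_i=1$, then the $\Pi_i$ are orthogonal, and at a real place where $\sigma$ has infinitesimal character $h$, the parameter of $\Pi$ is $\bigoplus_iI(h_i)$.
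 \item Let $\Pi$ be self-dual, cuspidal, unramified at all finite places and of trivial central character. Assume that its real parameters have the form $\bigoplus_iI(h_i)$ with $h_1>\ldots>h_m>0$. Then $\Pi$ is the transfer of some $\sigma$ that is unramified at all finite places.
 \end{enumerate}
\end{theorem}
In ii), the real parameters are not symplectic, which forces $\Pi$ to be orthogonal.

Let $\cH$ be the Hecke algebra generated by the coefficients of the characteristic polynomials, in the standard representation, of the Satake parameters at the places $v\nmid p$. Let $\cE$ be the reduced eigenvariety of $G$ of tame level one, formed with $\cH$ and the $U_p$-operators \cite{Lo}. It carries a system of eigenvalues $\psi:\cH\to\cO(\cE)$ and a finite morphism
$$
 (h,\theta):\:\cE\longrightarrow\cW(T')^d\times(T')^d,
$$
with one factor for each $v|p$. We normalize $h$ to interpolate infinitesimal characters. We need the following standard properties.
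\begin{itemize}
\item[(E1)] $\cE$ is equidimensional of dimension $dm$. Each point has a basis of affinoid neighborhoods that are finite over polydiscs $\Omega\subset\cW(T')^d$. Their irreducible components surject onto $\Omega$, and their rings are generated over $\cO(\Omega)$ by $\psi(\cH)$ and the characters of $\theta$.
\item[(E2)] Let $\sigma$ be unramified outside $p$, with infinitesimal characters $h_v$ and Iwahori-fixed eigenvectors of parameters $t_v$. Then $\sigma$ defines a \emph{classical} point, at which $\theta_v=t_vh_v(p)$. At such a point $\val\,\mu(\theta_v)\geq0$ for every dominant character $\mu$ of $T'$.
\item[(E3)] Let $z$ be a point whose weights satisfy (\ref{dominanteq}), and write $\theta_v=t_vh_v(p)$. If $z$ is not classical, it has a \emph{companion}: a point with the same $\psi$ and the same $t_v$, at which one $h_v$ is replaced by its image under a simple reflection. If the weights are far from the walls in terms of the valuation of $\theta$, then $z$ is classical.
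\end{itemize}
Property (E3) comes from the first step of the locally analytic BGG resolution \cite{Jo}.

Consider the points of integral weight at which all $h_{v,i}-h_{v,i+1}$ and all $h_{v,m}$ are large and positive in terms of the valuation of $\theta$. By (E1) they accumulate at every point of integral weight. They are classical and, as in Sect.\ \ref{siegelsec}, unramified at $p$. Their transfers are sums of regular self-dual cuspidal representations, to which \cite[Thm.\ 2.1.1]{BLGGT} applies. Consequently $\psi$ is attached to a self-dual pseudocharacter of $G_K$, unramified outside $p$. For every $C$, the points that are $C$-large at all $v|p$ accumulate at every point of integral weight.

\section{Continuation and classicality}

Every point of $\cC$ determines a triple $(h,\theta,\psi)$ for $G$. At each $v|p$ we apply $j$ to its weight and to its $\theta$. At a place above $\ell\neq p$ with residue degree $f$ we take the characteristic polynomial of $\spin(c_\ell)^f$. We say that the point \emph{occurs in $\cE$} if some point of $\cE$ has this triple. In this section we prove that $x_F$ occurs, and that the resulting point is classical.

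\subsection{The auxiliary form}\label{auxiliarysec}

Let $b$ be a bound for all $|\val\,\xi_i(\theta)|$ on $\cC$, and fix $C>2Nb+1$. Choose a $C$-large point $x'\in\cC^0$ that comes from an eigenform $F'$. Let $w'$ be its weight and $t'$ its parameter at $p$. Then $F'$ is of general type and spin-regular weight, and it does not depend on $K$.

\emph{For the rest of this section we assume that $F'$ has a strong cuspidal lifting over $K$.}

\begin{lemma}\label{startlemma}
 After applying $*$ to the coordinates at some of the places above $p$, the point $x'$ occurs in $\cE$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the representation given by Theorem \ref{arthurtheorem} ii). For each $v|p$ its infinitesimal character is $j(w')$ or $j(w')^*$. We choose the coordinates so that it is $h=j(w')$.

The Satake parameter of $\sigma_v$ is conjugate to $j(t')$ or to $j(t')^*$. In either case every root takes a value of valuation greater than $1$ in absolute value. So $\sigma_v$ is a full principal series, and the element in question is the parameter of an Iwahori-fixed eigenvector. In the second case, the dominant character $\mu=(1,\ldots,1,-1)$ would satisfy
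$$
 \val\,\mu\big(j(t')^*h(p)\big)=\val\,\lambda_m(\theta(x'))-2h_m\leq mb-C<0,
$$
contrary to (E2). So we are in the first case, and $\sigma$ gives the required point.
\end{proof}

We keep these coordinates, and write $z'$ for the point of $\cE$ just found.

\begin{lemma}\label{selmerlemma}
 The Bloch-Kato Selmer group $H^1_f(K,\mathfrak{so}(r_{F'}))$ is zero.
\end{lemma}
\begin{proof}
Let $L/K$ be a CM quadratic extension. By Lemma \ref{imagelemma}, the base change to $L$ of the lifting of $F'$ is cuspidal. A twist of it by a character is regular algebraic and conjugate self-dual.

Since $\hat G$ is its own derived group, the image of $G_{L(\zeta_{p^\infty})}$ is still Zariski dense in $\hat G$. The spin representation is irreducible and has distinct weights, so this image is enormous in the sense of \cite{NT23}. Under these hypotheses \cite[Thm.\ A]{NT23} gives $H^1_f(K,{\rm ad})=0$. Here ${\rm ad}={\rm End}(r_{F'})$, and an element $g\in G_K\smallsetminus G_L$ acts by $X\mapsto-r_{F'}(g)X^\dagger r_{F'}(g)^{-1}$, with $\dagger$ the adjoint for the invariant quadratic form. The summand $X^\dagger=-X$ is $\mathfrak{so}(r_{F'})$ with its usual action.
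\end{proof}

\subsection{Continuation along the family}

\begin{proposition}\label{continuationprop}
 Every point of $\cC$ occurs in $\cE$.
\end{proposition}
\begin{proof}
The fiber product of $\cC$ and $\cE$ over $\cW(T')^d\times(T')^d$ is finite over $\cC$. The condition that the two systems $\psi$ agree defines a closed subspace of it. Its image, which is the set of points that occur, is therefore Zariski closed. Since $\cC$ is irreducible, it suffices to show that this set contains a neighborhood of $x'$.

Choose a small polydisc $\Omega\subset\cW(T')^d$ around the weight of $z'$. Choose a neighborhood $\cE_\Omega$ of $z'$ as in (E1), and a neighborhood $\cC_\Omega$ of $x'$ that is finite over $\Omega$. Let
$$
 A\subset\cO(\cE_\Omega)\times\cO(\cC_\Omega)
$$
be the $\cO(\Omega)$-subalgebra generated by $\psi(\cH)$ and the characters of $\theta$. It is finite and reduced. Let $Z$ be the corresponding affinoid. Then $\cE_\Omega$ is a closed subspace of $Z$, the point $x'$ maps to $z'$, and $Z$ is the union of $\cE_\Omega$ and the image of $\cC_\Omega$.

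The traces of Frobenius elements lie in $A$. So the two pseudocharacters combine to one with values in $A$, which at $z'$ is the trace of the irreducible representation $r_{F'}|_{G_K}$. By Sects.\ \ref{siegelsec} and \ref{orthogonalsec}, Proposition \ref{periodprop} applies to a neighborhood of $z'$ in $Z$, at every $v|p$.

Consider a tangent vector of $Z$ at $z'$ whose image in $\Omega$ is zero. It defines a self-dual deformation of $r_{F'}|_{G_K}$, unramified outside $p$. By Schur's lemma the deformed pairing is symmetric, so the deformation has a class in $H^1(K,\mathfrak{so}(r_{F'}))$. Since $t'$ is unitary, no two Frobenius eigenvalues have ratio $p$. By Proposition \ref{periodprop} ii), the deformation is crystalline at all $v|p$. Lemma \ref{selmerlemma} now shows that it is trivial.

Thus $\psi$ is constant along the vector, and so is $\theta$, again by Proposition \ref{periodprop} ii). As these generate $A$ over $\cO(\Omega)$, the vector is zero.

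It follows that the tangent space of $Z$ at $z'$ has dimension at most $dm$. But $Z$ contains $\cE_\Omega$, which has dimension $dm$ at $z'$. So the local ring of $Z$ is regular of dimension $dm$, in particular a domain, and its surjection onto the local ring of $\cE$ is an isomorphism. Hence $Z$ and $\cE_\Omega$ agree near $z'$, and all points of $\cC$ near $x'$ occur in $\cE$.
\end{proof}

\subsection{Classicality}

\begin{proposition}\label{classicalprop}
 The point $z\in\cE$ given by $x_F$ is classical.
\end{proposition}
\begin{proof}
At every $v|p$, the point $z$ has weight $h=j(w)$ and parameter $j(t)$. By (\ref{ordereq}) this weight satisfies (\ref{dominanteq}), even when $h_m=0$.

Suppose that $z$ is not classical. Let $y$ be a companion as in (E3), with weight $h'=s_\alpha h$ at the place $v$. If $\alpha=e_a-e_{a+1}$, put $i=a$. If $\alpha=e_{m-1}+e_m$, put $i=m-1$. The reflection lowers the sum of the first $i$ coordinates by $h_a-h_{a+1}$ or by $h_{m-1}+h_m$, respectively. In both cases
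\begin{equation}\label{dropeq}
 h'_1+\ldots+h'_i\leq\langle\lambda_i,w\rangle-1.
\end{equation}

The points $y$ and $z$ have the same $\psi$. So the Galois representation at $y$ is $r_F|_{G_K}$, which is irreducible by Lemma \ref{imagelemma}. Apply Proposition \ref{periodprop} i) to a neighborhood of $y$, at the place $v$. It gives a Frobenius eigenvector with eigenvalue $\lambda_i(t)$ in
$$
 \Fil^{-(h'_1+\ldots+h'_i)}\Dc(\Lambda^ir_F).
$$
By (\ref{dropeq}), this contradicts Lemma \ref{refinementlemma}.
\end{proof}

\section{Applications}

\subsection{The transfer theorems}

The following is Theorem B.

\begin{theorem}\label{fieldtheorem}
 Let $F$ be of general type and nearly regular weight, and let $p$ and $F'$ be as in Sects.\ \ref{refinementsec} and \ref{auxiliarysec}. Let $K$ be a totally real field in which $p$ splits completely. If $F'$ has a strong cuspidal lifting over $K$, then so does $F$, and the lifting of $F$ is orthogonal.
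\end{theorem}
\begin{proof}
Propositions \ref{continuationprop} and \ref{classicalprop} give an automorphic representation $\sigma$ of $G(\A_K)$. Let $\Pi=\boxplus\,\Pi_i[d_i]$ be its transfer.

At the finite places not above $p$, the representation $\Pi$ has the required Satake parameters. These are unitary, so all $d_i=1$. At a place above $p$, the cuspidal support of $\Pi_v$ is given by $\spin(t)$. The corresponding principal series of $\GL_N$ is unitary, hence irreducible, and so equals $\Pi_v$. At a real place the parameter is $\bigoplus_{i\leq m}I(\langle\xi_i,w\rangle)$. Thus $\Pi$ is a strong lifting.

It remains to prove cuspidality. The representation $\Pi_1$ is self-dual and orthogonal. Its infinitesimal characters consist of integers, each occurring at most twice. Up to a twist by a power of $|\det|$, it is therefore algebraic, weakly regular and odd in the sense of \cite[Sect.\ 9]{FP}. By \cite[Thm.\ 9.10]{FP}, there is a semisimple $p$-adic representation $r_1$ of $G_K$ matching its Satake parameters almost everywhere.

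Let $\Gamma$ be the identity component of the Zariski closure of the image of $r_1\oplus r_F|_{G_K}$. The characteristic polynomial of $r_1$ divides that of $r_F$ at almost all Frobenius elements, hence on all of $\Gamma$. So the weights of $r_1$, for a maximal torus of $\Gamma$, are among the weights of $r_F$. By Lemma \ref{imagelemma}, $\Gamma$ surjects onto $\spin(\hat G)$, and so its Weyl group permutes the weights of $r_F$ transitively. It also preserves the weights of $r_1$. Hence $\dim r_1=N$ and $\Pi=\Pi_1$.
\end{proof}

\begin{theorem}\label{liftingtheorem}
 Let $F$ be of general type and nearly regular weight, and let $S$ be a finite set of primes. Then there is a totally real Galois field $K$, in which $S$ splits completely, such that $F$ has a strong, cuspidal, orthogonal lifting over every $K'\subset K$ with $K/K'$ solvable.
\end{theorem}
\begin{proof}
Apply Proposition \ref{regularprop} to $F'$ and $S\cup\{p\}$. The prime $p$ splits completely in every $K'$, so Theorem \ref{fieldtheorem} applies to each of these fields.
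\end{proof}

By (\ref{scalareq}), every scalar weight $k\geq8$ in degree $4$ is nearly regular. This proves Theorem A.

\subsection{Analytic properties of $L$-functions}

Let $F$ be as in Theorem A. We write $L$ for completed $L$-functions and $L_f$ for their finite parts. Since the $c_\ell(F)$ are unitary, all Euler products below converge absolutely for ${\rm Re}(s)>1$. The next two theorems make up Theorem C.

\begin{theorem}\label{analytictheorem}
 For $\rho=\rho_{16},\rho_{84},\rho_{126}$, the function $L(s,\pi_F,\rho)$ is meromorphic on $\C$, has neither zeros nor poles in ${\rm Re}(s)\geq1$, and satisfies
 $$
  L(s,\pi_F,\rho)=\varepsilon(s,\pi_F,\rho)L(1-s,\pi_F,\rho).
 $$
 The averages of $a(\ell)$ and of $a(\ell)^2$ over the primes are $0$ and $1$, respectively.
\end{theorem}
\begin{proof}
Let $K$ be as in Theorem A. By Brauer's theorem, the trivial character of ${\rm Gal}(K/\Q)$ equals $\sum n_i\,{\rm Ind}\,\chi_i$, where $n_i\in\Z$ and $\chi_i$ is a one-dimensional character of a solvable subgroup ${\rm Gal}(K/K_i)$. Let $\Pi^{(i)}$ be the lifting over $K_i$. Since the liftings are strong, we have
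\begin{equation}\label{brauereq}
 L(s,\pi_F,R\circ\rho_{16})=\prod_iL(s,\Pi^{(i)},R\otimes\chi_i)^{n_i}
\end{equation}
for $R$ the standard representation of $\GL_{16}$, its exterior square or its symmetric square. Each factor is meromorphic, satisfies the expected functional equation, and does not vanish on ${\rm Re}(s)=1$; see \cite{Sh90,Sh97}. For the standard representation each factor is entire.

By Lemma \ref{imagelemma}, $\Pi^{(i)}$ has no non-trivial self-twist. So $L(s,\Pi^{(i)}\times\Pi^{(i)}\chi_i)$ has a pole on ${\rm Re}(s)=1$ only if $\chi_i=1$, and then only a simple one at $s=1$. As $\Pi^{(i)}$ is orthogonal, this pole belongs to the symmetric square. The $n_i$ with $\chi_i=1$ add up to $1$. Hence the only zero or pole of (\ref{brauereq}) on this line is a simple pole at $s=1$ for $R=\Sym^2$. Now
$$
 \Lambda^2\rho_{16}=\rho_{36}+\rho_{84},\qquad\Sym^2\rho_{16}=1+\rho_9+\rho_{126}.
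$$
The $L$-functions for $\rho_9$ and $\rho_{36}$ are the standard and exterior square $L$-functions of the orthogonal cuspidal transfer to $\GL_9$. They have all the asserted properties, and the first statement follows on dividing. The second follows from the usual Tauberian argument, since $a(\ell)={\rm tr}\,\rho_{16}(c_\ell(F))$.
\end{proof}

Formula (\ref{brauereq}) does not control poles inside the critical strip. For the spin $L$-function we can exclude them with an Eisenstein series on $E_6$. The argument is Kim's \cite{Kim} for generic representations, applied here to a theta lift of $F$.

\begin{theorem}
 The function $L(s,\pi_F,\rho_{16})$ is entire.
\end{theorem}
\begin{proof}
Let $V_0=E_8\otimes\Q$, and let $V$ be the sum of $V_0$ and a hyperbolic plane. For a suitable additive character, the holomorphic discrete series of weight $k$ occurs in the theta correspondence with the compact group ${\rm O}(8)$, and hence with ${\rm O}(9,1)$. Unramified representations occur in the correspondence with the split group ${\rm O}(10)$.

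The standard $L$-function of $F$ is holomorphic and non-zero at $s=1$. By the criteria of \cite{Ya} and \cite[Sect.\ 11]{GQT}, the global theta lift to ${\rm O}(V_0)$ therefore vanishes, and the lift to ${\rm O}(V)$ is cuspidal and non-zero. Passing to similitudes, we obtain a cuspidal representation $\tau$ of ${\rm PGSO}(V)(\A)$. It is unramified at every prime, and its Satake parameters are the images of the $c_\ell(F)$ under $\Spin_9\subset\Spin_{10}$; see \cite{CG} for the similitude correspondence. Both half-spin representations restrict to $\rho_{16}$.

Consider the adjoint group of type $E_6$ and $\Q$-rank two attached to the definite octonions. It is split at every prime. It has a maximal parabolic subgroup, which is not self-associate, whose Levi factor has adjoint group ${\rm PGSO}(V)$. The dual Levi factor acts on the dual unipotent radical by a half-spin representation. By \cite{La}, on vectors that are spherical at all primes, the global intertwining operator for $\tau$ is
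$$
 \frac{L_f(s,\pi_F,\rho_{16})}{L_f(s+1,\pi_F,\rho_{16})}\,M_\infty(s).
$$
For a parabolic that is not self-associate, this operator is holomorphic in ${\rm Re}(s)>0$ \cite[IV.3.12]{MW}. The archimedean operator $M_\infty(s)$ does not vanish identically at any $s$, as one sees on sections supported in the open cell. The denominator is holomorphic in ${\rm Re}(s)>0$, and hence so is the numerator.

The archimedean factor is a product of functions $\Gamma_\C(s+h)$ with $h\geq0$, so the completed $L$-function is also holomorphic in ${\rm Re}(s)>0$. The functional equation of Theorem \ref{analytictheorem} finishes the proof.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{99}\small
\bibitem{AIP} F.~Andreatta, A.~Iovita, V.~Pilloni, $p$-adic families of Siegel modular cuspforms, \emph{Ann. of Math.} 181 (2015).
\bibitem{Ar} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
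\bibitem{AGI} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez, S.~W.~Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.
\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).
\bibitem{BC} J.~Bella\"iche, G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324, 2009.
\bibitem{CFK} Y.~Cai, S.~Friedberg, E.~Kaplan, Doubling constructions: global functoriality for non-generic cuspidal representations, arXiv:1802.02637.
\bibitem{CEG} F.~Calegari, M.~Emerton, T.~Gee, Globally realizable components of local Galois deformation rings, \emph{J. Inst. Math. Jussieu} 21 (2022).
\bibitem{Ch04} G.~Chenevier, Familles $p$-adiques de formes automorphes pour $\GL_n$, \emph{J. reine angew. Math.} 570 (2004).
\bibitem{Ch11} G.~Chenevier, On the infinite fern of Galois representations of unitary type, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 44 (2011).
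\bibitem{CG} G.~Chenevier, W.~T.~Gan, Triality and functoriality, arXiv:2510.21169.
\bibitem{CT} G.~Chenevier, O.~Ta\"ibi, Discrete series multiplicities for classical groups over $\Z$ and level $1$ algebraic cusp forms, \emph{Publ. Math. IH\'ES} 131 (2020).
\bibitem{FP} N.~Fakhruddin, V.~Pilloni, Hecke operators and the coherent cohomology of Shimura varieties, \emph{J. Inst. Math. Jussieu} 22 (2023).
\bibitem{GQT} W.~T.~Gan, Y.~Qiu, S.~Takeda, The regularized Siegel-Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).
\bibitem{GT} T.~Gee, O.~Ta\"ibi, Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$, \emph{J. \'Ec. polytech. Math.} 6 (2019).
\bibitem{HD} C.~Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
\bibitem{Jo} O.~T.~R.~Jones, An analogue of the BGG resolution for locally analytic principal series, \emph{J. Number Theory} 131 (2011).
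\bibitem{Kim} H.~Kim, Langlands-Shahidi method and poles of automorphic $L$-functions II, \emph{Israel J. Math.} 117 (2000).
\bibitem{Ki} M.~Kisin, Overconvergent modular forms and the Fontaine-Mazur conjecture, \emph{Invent. Math.} 153 (2003).
\bibitem{KS} A.~Kret, S.~W.~Shin, Galois representations for general symplectic groups, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{La} R.~P.~Langlands, \emph{Euler products}, Yale University Press, 1971.
\bibitem{Lo} D.~Loeffler, Overconvergent algebraic automorphic forms, \emph{Proc. Lond. Math. Soc.} 102 (2011).
\bibitem{Mo} C.~M{\oe}glin, Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet de Langlands, \emph{J. Lie Theory} 19 (2009).
\bibitem{MW} C.~M{\oe}glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{NT21} J.~Newton, J.~Thorne, Symmetric power functoriality for holomorphic modular forms, \emph{Publ. Math. IH\'ES} 134 (2021).
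\bibitem{NT23} J.~Newton, J.~Thorne, Adjoint Selmer groups of automorphic Galois representations of unitary type, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{PT} S.~Patrikis, R.~Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} 151 (2015).
\bibitem{PSS} A.~Pitale, A.~Saha, R.~Schmidt, Transfer of Siegel cusp forms of degree $2$, \emph{Mem. Amer. Math. Soc.} 232 (2014).
\bibitem{Se} J.-P.~Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981).
\bibitem{Sh90} F.~Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, \emph{Ann. of Math.} 132 (1990).
\bibitem{Sh97} F.~Shahidi, On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$, \emph{Pacific J. Math.} 181 (1997).
\bibitem{Ta19} O.~Ta\"ibi, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, \emph{J. Eur. Math. Soc.} 21 (2019).
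\bibitem{Ta25} O.~Ta\"ibi, The Euler characteristic of $\ell$-adic local systems on $\mathcal A_n$, arXiv:2510.00656.
\bibitem{Ya} S.~Yamana, $L$-functions and theta correspondences, \emph{Invent. Math.} 196 (2014).
\end{thebibliography}

\end{document}
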